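\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\Tr}{{\rm Tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\Sine}{{\rm Sine}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\pf}[1]{\noindent{\bf Proof of #1:}}
\numberwithin{equation}{section}

\title{Free convolution and local eigenvalue statistics of random diagonal deformations of deterministic matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

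\begin{document}
\maketitle

\begin{abstract}
We study $M_N=A_N+V_N$, where $A_N$ is a deterministic Hermitian matrix and $V_N$ is diagonal with i.i.d.\ entries taking at least three values. We assume that the resolvent of $A_N$, at a fixed distance from the real axis, is entrywise polynomially close to a scalar matrix, and that the weights $|(A_N)_{ij}|^2$ form an expander. At every energy in the bulk of the limiting free convolution, we prove that the rescaled eigenvalues converge to the sine process of the GOE if $A_N$ is real, and to that of the GUE if $A_N$ is quantitatively far from real. Wigner--Dyson statistics thus hold for Anderson models with only $N$ random variables, with no smoothness or moment assumption. The method also applies to deterministic unitary matrices multiplied by random phases, and gives explicit non-random quantum graphs with GOE statistics in the large graph limit. It uses neither Dyson Brownian motion nor loop equations: subordination turns the resolvent at a real energy into an approximate martingale, and a two-replica inequality shows that its random principal submatrices are rotationally invariant.
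\end{abstract}

\section{Introduction}

When E. Wigner proposed random matrices as a model for nuclear levels, he expected their local statistics to describe Hamiltonians which contain far less randomness than the model does. For sums of matrices, the global part of this picture belongs to free probability. If $X_N$ is a normalized Wigner matrix and $A_N$ is deterministic, the spectral measure of $X_N+A_N$ is close to the free convolution of the semicircle law with that of $A_N$. In \cite{CDFF}, M. Capitaine, C. Donati-Martin, D. F\'eral and M. F\'evrier showed that the subordination function of this convolution also locates individual eigenvalues outside the bulk, and they suggested that the role of subordination is not tied to their model. This was confirmed in \cite{BBCF} for sums $A_N+O_NB_NO_N^*$ with $O_N$ Haar distributed.

Inside the bulk, individual eigenvalues are described by the sine processes, on the scale set by the density of the free convolution. This was proved for deformed Wigner matrices in \cite{LSSY}, at fixed energy for ensembles with a Gaussian component in \cite{LSY}, and for Haar rotated sums in \cite{CL}, following the local law of \cite{BES}. More recently, P. Bourgade and J. Huang \cite{BH} characterized the sine processes by loop equations, and bulk universality was obtained for polynomials in Wigner matrices \cite{GHW} and for random regular graphs \cite{OAI}, \cite{HHW}. In all these models the off-diagonal part of the matrix is random.

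Much less randomness is needed for asymptotic freeness. A diagonal matrix with i.i.d.\ entries is already asymptotically free from many deterministic matrices with small off-diagonal entries; see \cite{AF}, \cite{DLS} for results of this kind. It is natural to ask whether free convolution and the sine process then still describe the spectrum down to the spacing of eigenvalues. This is the question of Wigner--Dyson statistics for an Anderson model, that is, for a fixed hopping matrix in a random potential. It is supported by numerical experiments on deterministic frames \cite{HZG}. Its multiplicative version, a fixed unitary matrix times random phases, is a standard form of the Bohigas--Giannoni--Schmit conjecture \cite{BGS} for quantum graphs \cite{KS}. G. Tanner \cite{Tanner} conjectured that random matrix statistics appear there when the squared moduli of the entries form a Markov matrix with a sufficient spectral gap; see \cite{GA} for a supersymmetric argument. We know of no earlier proof of convergence to the sine process in either setting. The usual methods do not apply directly, since a Wigner component cannot be extracted from a diagonal matrix and the rows have no independent entries to average over.

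In this paper we answer the question for the following models $M_N=A_N+V_N$.
\begin{itemize}
\item $V_N=\diag(v_1,\ldots,v_N)$, where the $v_j$ are i.i.d.\ with a law $\mu$ on $\R$ whose support contains at least three points.
\item $A=A_N$ is deterministic and Hermitian, $\sup_N\|A_N\|<\infty$, and there are a probability measure $\nu$ and a constant $c>0$ such that the following hold for large $N$.
\begin{itemize}
\item[(A1)] For each $z\in\C^+$ there is $\alpha>0$ such that
$$\max_{i,j}\left|[(z-A)^{-1}]_{ij}-\delta_{ij}\int\frac{d\nu(x)}{z-x}\right|=O(N^{-\alpha}).$$
\item[(A2)] $\sum_{i,j}|A_{ij}|^2|f_i-f_j|^2\geq c\sum_i|f_i|^2$ whenever $\sum_if_i=0$.
\item[(A3)] Either $A$ is real, and we set $\beta=1$, or
$$\sum_{i,j}|A_{ij}f_j-\bar A_{ij}f_i|^2\geq c\sum_i|f_i|^2\quad\text{for all }f\in\C^N,$$
and we set $\beta=2$.
\end{itemize}
\end{itemize}
No information on $A_N$ below the macroscopic spectral scale is required. Condition (A2) prevents $M_N$ from splitting into blocks, and (A3) fixes the symmetry class. Our main result, Theorem \ref{main}, states that at every energy $E$ in the bulk of $\mu\boxplus\nu$, with density $\rho(E)$,
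$$\sum_{i=1}^N\delta_{N\rho(E)(\lambda_i(M_N)-E)}\longrightarrow\Sine_\beta\qquad\text{in distribution}.$$
Here are some matrices to which it applies. In a) and b), (A1) follows from $(z-A)^{-1}=(z+A)(z^2-A^2)^{-1}$, and $\nu=\frac12(\delta_{-1}+\delta_1)$.
\begin{itemize}
\item[a)] Normalized symmetric Hadamard matrices ($\beta=1$). Also the Paley matrices, whose entries are the Legendre symbols $N^{-1/2}\left(\frac{j-k}{N}\right)$, for primes $N\equiv1$ mod $4$ ($\beta=1$), and the same matrices multiplied by $i$ for primes $N\equiv3$ mod $4$ ($\beta=2$).
\item[b)] The normalized adjacency matrix of the incidence graph of a finite projective plane, with its two trivial eigenvalues set to zero. This graph has degree of order $\sqrt N$.
\item[c)] Almost every \emph{fixed} realization of the Wigner matrices of \cite{CDFF}, or of their real analogues. Here (A1) follows from \cite{EYY}, and (A2), (A3) from standard norm bounds for matrices with independent entries.
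\end{itemize}
Two-valued potentials are covered under an explicit additional condition (Remark \ref{two}). Theorem \ref{unitary} is the multiplicative analogue; it establishes the behavior predicted in \cite{Tanner} for random phases, when the gap is of order one and the entries are polynomially small. Corollary \ref{graph} deduces GOE statistics for an explicit sequence of Laplacians on metric graphs, with no disorder at all. We do not treat graphs of bounded degree, nor the edges of the spectrum.

The proof works at one real energy. We first replace each $v_j$ by a complex constant given by subordination, and then restore the true values one at a time, in a random order. When $n$ sites remain to be restored, the system is described by a unitary $n\times n$ scattering matrix. Universality then results from two phenomena:
\begin{enumerate}
\item by the subordination equation, the entries of the scattering matrix are almost martingales; they stay small for all large $n$ and become approximately Gaussian;
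\item by a Cauchy--Schwarz inequality for two replicas of the last sites, this approximate statement at a single scale implies that a random principal submatrix of $(E-M_N)^{-1}$, suitably normalized, is exactly rotationally invariant in the limit.
\end{enumerate}
A group theoretic argument then shows that the Cayley transform of this submatrix belongs to one of Dyson's circular ensembles, and its eigenvalues determine those of $M_N$ near $E$.

Several ingredients have antecedents. The complex constant is that of the coherent potential approximation, related to freeness in \cite{NS}. Martingale proofs of local laws appear in \cite{SW}, and the operation of closing one site is the projection between unitary groups studied in \cite{Neretin}. The link between scattering matrices and circular ensembles is classical in physics \cite{BlS}, \cite{Brouwer}, and the recovery of the sine process from the corners of an infinite Cauchy matrix is due to A. Borodin and G. Olshanski \cite{BO}. Gaussian behavior of eigenvectors at random sites is central in work on regular graphs such as \cite{BS}, and our use of inner products is in the spirit of \cite{DF}.

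The paper is organized as follows. Section \ref{free} reduces the problem to a unitary model. Section \ref{scatt} bounds the scattering matrices and Section \ref{resolv} the resolvent. The Gaussian approximation is proved in Section \ref{gauss} and the rotational invariance in Section \ref{invar}. The limit is identified in Section \ref{ident}, and the last section contains the main theorems. A martingale estimate is proved in the Appendix.

We will use the following notations.
\begin{itemize}
\item[-] $g_\tau(z)=\int(z-x)^{-1}d\tau(x)$ is the Stieltjes transform of $\tau$.
\item[-] $\|Y\|$, $\|Y\|_2$, $\|Y\|_1$ are the operator, Hilbert--Schmidt and trace norms, and $|v|_p$ is the $\ell^p$ norm of a vector, $|v|=|v|_2$. We set $\Re Y=(Y+Y^*)/2$ and $\Im Y=(Y-Y^*)/2i$. The entrywise product satisfies $\|Y\circ Y'\|\le\|Y\|\|Y'\|$. Schur's test bounds $\|Y\|$ by the largest absolute row or column sum.
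\item[-] $1_I$ is the coordinate projection on $I\subset\{1,\ldots,N\}$, and $Y|_I$ the principal submatrix. Matrices indexed by $I$ are extended by zero when needed. In dimension $n$, $\Pi$ is the matrix with all entries $1/n$.
\item[-] $\mathbb O_\ell$ is the orthogonal group if $\beta=1$ and the unitary group if $\beta=2$. The circular ensemble is the COE or the CUE accordingly. $\Sine_\beta$ is the limit of its eigenangles multiplied by $\ell/2\pi$. This process has intensity one, is invariant under translations and reflection, and is also the bulk limit of the GOE or GUE \cite{Mehta}. Point processes carry the vague topology.
\item[-] Constants $C,c$ do not depend on $N$ or $n$. An event holds with high probability if its probability tends to one, and with overwhelming probability if its complement has probability $O(N^{-q})$ for all $q$. We write $X\prec Y$ if, for each $\epsilon>0$, $|X|\le N^\epsilon Y$ with overwhelming probability.
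\end{itemize}

\section{Free convolution and the unitary model}\label{free}

\subsection{Subordination in the bulk}

There are analytic self-maps $\omega_1,\omega_2$ of $\C^+$ such that
$$g_{\mu\boxplus\nu}(z)=g_\nu(\omega_1(z))=g_\mu(\omega_2(z))=\frac1{\omega_1(z)+\omega_2(z)-z};$$
see \cite{Biane}, \cite{BB}. We say that $E\in\R$ is in the \emph{bulk} if the limit $g=g_{\mu\boxplus\nu}(E+i0)$ exists, is finite, and $\rho(E):=-\Im g/\pi>0$. This holds at almost every point where the density is positive. For such $E$ there are two numbers $\omega_1,\omega_2\in\C^+$ with
\begin{equation}\label{sub}
g=g_\nu(\omega_1)=g_\mu(\omega_2)=\frac1{\omega_1+\omega_2-E}.
\end{equation}
Indeed, $\nu$ is compactly supported and $g\neq0$, so $\omega_1(E+iy)$, and then $\omega_2(E+iy)$, stay bounded as $y\downarrow0$. Take limits along a subsequence. One of them is in $\C^+$, because $\Im(1/g)>0$. Then so is the other, because $\Im(1/g_\tau(\omega))>\Im\omega$ on $\C^+$ unless $\tau$ is a point mass. Here $\nu$ is not a point mass, since (A2) bounds $\sum_{j\neq i}|A_{ij}|^2$ from below.

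\subsection{Admissible unitary matrices}

Let $D=\diag(\zeta_1,\ldots,\zeta_N)$, where the $\zeta_j$ are i.i.d.\ on the unit circle, with a law independent of $N$. Let $s$ be a number with $|s|<1$, and assume that
\begin{equation}\label{center}
\E\chi_j=0,\qquad\text{where}\quad\chi_j=\frac{\kappa\zeta_j}{1-s\zeta_j},\quad\kappa=\sqrt{1-|s|^2}.
\end{equation}
In particular $\zeta_j$ is not constant. The $\chi_j$ are bounded, and $|\chi_j|=|\kappa+s\chi_j|$ gives $\E|\chi_j|^2=1$. Put $\gamma=\E\chi_j^2$.

To a unitary matrix $S$ of any size we attach $B=(S-s)/\kappa$. By unitarity,
\begin{equation}\label{rows}
\|B\|\le C,\qquad\sum_j|B_{ij}|^2=\sum_j|B_{ji}|^2=1+O(|B_{ii}|).
\end{equation}
The \emph{kernels} of $S$ are the matrices
$$T_1=B\circ\bar B-\Pi,\qquad T_2=\gamma B\circ B,\qquad T_3=\gamma B\circ B^T,$$
together with $T_4=B\circ B^*$ when $\beta=2$. A sequence $U=U_N$ of deterministic unitary matrices, symmetric if $\beta=1$, is \emph{admissible} if, for $S=U$, some $\alpha\in(0,1/2]$ and all large $N$,
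\begin{equation}\label{adm}
\max_{i,j}|B_{ij}|^2\le N^{-\alpha},\qquad\|(1-T)^{-1}\|\le C\quad\text{for each kernel }T.
\end{equation}
We embed $U=U(0)$ in a family $U(z)$, holomorphic near $\C^+\cup\R$, unitary on $\R$, of norm less than one on $\C^+$, symmetric if $\beta=1$, and such that
\begin{equation}\label{family}
\|U(x)-U\|\le\frac{C|x|}N\quad(x\in\R),\qquad\|U(iy)\|\le1-\frac{cy}N\quad(0<y\le N).
\end{equation}
We call this an \emph{admissible family}; $e^{iz/N}U$ is an example. After decreasing $\alpha$, the matrices $U(x)$, $|x|\le N^{1/4}$, are admissible with uniform constants.

\begin{proposition}\label{reduce}
Let $M_N$ be as in the Introduction and let $E$ be in the bulk. Put $\eta=\Im\omega_1$ and
$$\xi_j=v_j-E+\omega_1,\qquad\zeta_j=\xi_j/\bar\xi_j,\qquad s=1-2i\eta g,$$
$$U(z)=1-2i\eta(\omega_1+z/N-A)^{-1}.$$
Then \eqref{center} holds and $U(z)$ is an admissible family. For real $x$, with $\xi=\diag(\xi_j)$ and $G=(E+x/N-M_N)^{-1}$,
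\begin{equation}\label{cayleyG}
(1-DU(x))^{-1}=\frac i{2\eta}(\bar\xi+\xi G\bar\xi),
\end{equation}
each side being defined when the other is.
\end{proposition}

\pf{Proposition \ref{reduce}} From \eqref{sub} one computes
\begin{equation}\label{comp}
\kappa^2=4\eta|g|^2\Im\omega_2>0,\qquad\bar\xi_j-s\xi_j=-2i\eta g(\omega_2-v_j),
\end{equation}
$$\chi_j=\frac{i\kappa}{2\eta g^2}\Big(\frac1{\omega_2-v_j}-g\Big),\qquad B=-\frac{2i\eta}\kappa(G_0-g),\qquad G_0=(\omega_1-A)^{-1}.$$
So \eqref{center} is the equation $g=g_\mu(\omega_2)$, and the first part of \eqref{adm} follows from (A1). With $h=\Re\omega_1+z/N-A$ we have $U(z)=(h-i\eta)(h+i\eta)^{-1}$. This gives the properties required of the family. It also gives $1-DU(x)=-2i\eta\,\bar\xi^{-1}G^{-1}(h+i\eta)^{-1}$, which is \eqref{cayleyG} since $h+i\eta=G^{-1}+\xi$.

It remains to invert $1-T$. The variable $\chi_j$ takes at least three values on a circle, so it does not lie on a line through $0$, and $|\gamma|<1$. By \eqref{rows} and Schur's test, $\|T_2\|,\|T_3\|\le|\gamma|+o(1)$. Next, for $f\in\C^N$ and $F=\diag(f)$, \eqref{rows} gives
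\begin{align*}
\|BF-FB\|_2^2&=2\Re f^*(1-B\circ\bar B)f+o(|f|^2),\\
\|BF-FB^T\|_2^2&=2\Re f^*(1-B\circ B^*)f+o(|f|^2).
\end{align*}
We have $G_0F-FG_0=G_0(AF-FA)G_0$ and $G_0F-FG_0^T=G_0(AF-FA^T)G_0^T$, and $\|G_0^{-1}\|\le C$. Therefore (A2) yields $\Re(1-T_1)\geq c$, and (A3) yields $\Re(1-T_4)\geq c$ when $\beta=2$. $\Box$

\begin{remark}\label{two}
The assumption on the support of $\mu$ is only used to invert $1-T_2$ and $1-T_3$. All our results therefore hold for two-valued potentials at the bulk energies where these two matrices have bounded inverses. For instance, let $A$ be a normalized symmetric Hadamard matrix and $v_j=\pm\lambda$ with equal probabilities. Then $T_2=T_3=\lambda^2(\omega_1\omega_2)^{-2}\Pi$ and $\omega_1\omega_2=E\omega_2-\lambda^2$. The last number is not real if $E\ne0$, so every nonzero bulk energy is covered.
\end{remark}

\subsection{Open sites and scattering matrices}

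Let $U$ be unitary and assume that $1-DU$ is invertible. For a set $I$ of sites, called \emph{open}, define
$$D_I=D(1-1_I),\qquad R^I=(1-D_IU)^{-1},\qquad S^I=(UR^I)|_I.$$
The inverse exists, since $D_IUv=v$ forces $1_IUv=0$ and so $DUv=v$. These matrices do not depend on $(\zeta_j)_{j\in I}$, and $1_IR^I=1_I$.

\begin{lemma}\label{alg}
\begin{itemize}
\item[(i)] $R^I1_IR^{I*}=R^{I*}U^*1_IUR^I=2\Re R^I-1$. The matrix $S^I$ is unitary, and it is symmetric if $U$ is.
\item[(ii)] For $k\in I$, $\displaystyle R^{I\setminus k}=R^I+\frac{\zeta_k}{1-\zeta_kS^I_{kk}}R^Ie_ke_k^*UR^I$.
\item[(iii)] If $I\subset J$ and $F=J\setminus I$, then
$$R^I|_F=(1-D|_F\,S^J|_F)^{-1},\qquad R^I=R^J+R^J1_J(R^I-1)1_JR^{J*}.$$
The first formula also holds when $U$ is a strict contraction.
\end{itemize}
\end{lemma}

\pf{Lemma \ref{alg}} Put $Y=1-D_IU$. Then $Y+Y^*-YY^*=1_I$ and $Y+Y^*-Y^*Y=U^*1_IU$, which gives the identities in (i). Restricting the second one to $I$ gives $S^{I*}S^I=1$. Symmetry follows from $UR^I=(U^{-1}-D_I)^{-1}$. Point (ii) is the rank one resolvent formula.

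For (iii), put $\Delta=D1_F$ and $Q=1_JUR^J$. Then
$$R^I=R^J(1-\Delta Q)^{-1}=R^J+R^J(1-\Delta S^J)^{-1}\Delta Q.$$
Restriction to $J$ gives $R^I|_J=(1-\Delta S^J)^{-1}$. This matrix is block triangular, whence the first formula. Multiplying $Q(1-D_JU)=1_JU$ on the right by $U^*D_J^*$ gives $Q(1-U^*D_J^*)=Q1_J$, that is, $Q=S^JR^{J*}$. The second formula follows. $\Box$

\medskip
We now normalize the resolvent so that its rows will have the same limiting law for all values of $\zeta_j$. Let $\dd_j$ be a fixed measurable square root of the unimodular number $(\zeta_j-\bar s)/(1-s\zeta_j)$, and let $\cc_j=(1-s\zeta_j)\dd_j/\kappa$. With the corresponding diagonal matrices, set
\begin{equation}\label{defK}
\cN^J=1+2\cc^*\big(R^J-(1-sD)^{-1}\big)\cc,\qquad K=-i\cN^\emptyset.
\end{equation}

\begin{lemma}\label{norm}
\begin{itemize}
\item[(i)] Let $J,F$ be disjoint and $\Sigma=S^{J\cup F}|_F$. Then
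$$\cN^J|_F=(1+W)(1-W)^{-1},\qquad W=\dd|_F\,(\Sigma-s)(1-\bar s\Sigma)^{-1}\,\dd|_F.$$
\item[(ii)] With $\mathcal Y=\cc^*R^J1_J$ and $Z=(2R^\emptyset-1)|_J$,
$$\mathcal Y\mathcal Y^*=\Re\cN^J,\qquad K=\Im\cN^J-i\,\mathcal YZ\mathcal Y^*.$$
The matrices $K$ and $iZ$ are Hermitian, and $K$ is real if $U$ is symmetric.
\end{itemize}
\end{lemma}

\pf{Lemma \ref{norm}} Restrict all diagonal matrices to $F$, and write $R=R^J|_F=(1-D\Sigma)^{-1}$ and $\hat\Sigma=(\Sigma-s)(1-\bar s\Sigma)^{-1}$. Expanding, one finds $(1-sD)(1-\dd^2\hat\Sigma)(1-\bar s\Sigma)=\kappa^2(1-D\Sigma)$. Since $\Sigma R=D^*(R-1)$,
$$(1-\dd^2\hat\Sigma)^{-1}=\kappa^{-2}\big[(1-sD)^*R+\bar sD^*\big](1-sD).$$
Subtract the same identity for $\Sigma=s$ and conjugate by $\dd$. This gives $(1-W)^{-1}=1+\cc^*(R-(1-sD)^{-1})\cc$, which is (i). The formulas in (ii) follow from Lemma \ref{alg} (i), (iii) and $2\Re(1-s\zeta_j)^{-1}-1=|\cc_j|^{-2}$. The last assertions follow by taking the open set empty. $\Box$

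\section{Estimation of the scattering matrices}\label{scatt}

Let $U$ be admissible, with $1-DU$ almost surely invertible. We close the sites in a uniformly random order $k_N,k_{N-1},\ldots,k_1$, independent of $D$. At \emph{stage} $n$ the open set is $I_n=\{k_1,\ldots,k_n\}$, so that time runs downwards from $N$. Let $\F_n$ be generated by the $k_m$ and $\zeta_{k_m}$, $m>n$, and by any auxiliary variables independent of $D$ and of the order. Write $\E_n=\E[\,\cdot\,|\F_n]$. Given $\F_n$, the site $k=k_n$ is uniform in $I_n$ and $\zeta_k$ is independent of it.

Let $B=B^{(n)}$ be attached to $S^{I_n}$, and use a prime for stage $n-1$. Lemma \ref{alg} (ii) reads
\begin{equation}\label{step}
B'_{ij}=B_{ij}+\tau B_{ik}B_{kj}\quad(i,j\ne k),\qquad\tau=\frac{\chi_k}{1-\chi_kB_{kk}}.
\end{equation}
When $B_{kk}$ is small, $\tau$ is bounded and its moments with respect to $\zeta_k$ satisfy
\begin{equation}\label{tau}
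\E_\zeta\tau=\gamma B_{kk}+O(|B_{kk}|^2),\quad\E_\zeta|\tau|^2=1+O(|B_{kk}|),\quad\E_\zeta\tau^2=\gamma+O(|B_{kk}|).
\end{equation}

Put $\bar n=\min(n,N^\alpha)$. Consider $\F_{n-1}$-measurable increments $\Delta_n$, which are scalars or matrices supported on $I_n\times I_n$. They may carry one or two sites as indices, in which case they vanish unless these sites are in $I_n$. We say that they have \emph{size} $\phi_n$ if
$$\|\Delta_n\|\le C\phi_n,\qquad\|\E_n\Delta_n\|\le\frac{C\phi_n}n,\qquad\|\E_n\Delta_n\Delta_n^*\|+\|\E_n\Delta_n^*\Delta_n\|\le\frac{C\phi_n^2}n.$$
The next lemma is proved in the Appendix.

\begin{lemma}\label{mart}
Let $0<\epsilon<\vartheta$ and $n_0\le N$. For increments of size $\bar n^{-\vartheta}$, with probability at least $1-C\exp(-\bar n_0^{\epsilon/3})$, one has $\|\sum_{m>n}\Delta_m\|\le C\bar n^{-\vartheta+\epsilon}$ for all $n\geq n_0$ and all indices.
\end{lemma}

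Fix $\delta\in(0,1/10]$ and a large constant $C_0$, and let
$$\Lambda=\Lambda_n=\bar n^{-1/2+\delta},\qquad\theta_n=C_0\sqrt{n/N}+\bar n^{-1/5}.$$
Note that $\sum_{n\le N}\theta_n^t/n\le C_t$ for every $t>0$. We call stage $n$ \emph{good} if, for all $i,j\in I_n$ and each kernel $T$ of $S^{I_n}$,
\begin{align}
\|(1-T)^{-1}-1\|&\le\theta_n,\label{G1}\\
\textstyle\sum_l(|B_{il}|^4+|B_{li}|^4)&\le\bar n^{-1+\delta/2},\label{G2}\\
|B_{ii}|&\le\bar n^{-1/2+\delta/2},\label{G3}\\
|B_{ij}|&\le\Lambda_n.\label{G4}
\end{align}
Since $\|T\|\le C$ always holds, \eqref{G1} implies $\|T\|\le C\theta_n$.

\begin{proposition}\label{apriori}
There is $c>0$ such that, for large $N$ and every $n_0\le N$, all stages $n\geq n_0$ are good with probability at least $1-C\exp(-\bar n_0^c)$.
\end{proposition}

\pf{Proposition \ref{apriori}} We may assume that $n_0$ is large. Stage $N$ is good by \eqref{rows} and \eqref{adm}. Each increment below is set to zero as soon as a stage which is not good has been reached. We work on the event where Lemma \ref{mart} holds for all of them, with $\epsilon=\delta/10$, and we show that stage $n\geq n_0$ is good if all earlier stages are. We use Gronwall's lemma in this form: if $0\le u_n\le\phi_n+\sum_{m>n}a_mu_m$, with $\phi$ nonincreasing, $a_m\geq0$ and $\sum a_m\le C$, then $u_n\le e^C\phi_n$.

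\medskip\noindent{\it Step 1: the kernels.} Each kernel has the form $T=wY-\iota\Pi$, where $Y=B\circ B^\sharp$ and $\iota\in\{0,1\}$. The matrix $B^\sharp$ satisfies \eqref{step} with $\tau^\sharp\in\{\tau,\bar\tau\}$, and $\E_\zeta\tau\tau^\sharp=w+O(\Lambda)$. Thus, for $i,j\ne k$,
$$T'_{ij}=T_{ij}+\frac{T_{ik}T_{kj}}{1-T_{kk}}+\Xi_{ij},$$
where $\Xi$ is supported on $I_{n-1}\times I_{n-1}$ and
\begin{align*}
\Xi_{ij}={}&w\tau B_{ik}B^\sharp_{ij}B_{kj}+w\tau^\sharp B^\sharp_{ik}B_{ij}B^\sharp_{kj}\\
&+w\tau\tau^\sharp Y_{ik}Y_{kj}-\frac{T_{ik}T_{kj}}{1-T_{kk}}-\frac{\iota n}{n-1}\Pi_{ik}\Pi_{kj}.
\end{align*}
Each of these five terms is a bounded scalar times a product $P_kQ_k$ of $\F_n$-measurable matrices with
$$\|P_k\|+\|Q_k\|\le C\Lambda,\qquad\sum_{k\in I_n}P_kP_k^*\le C,\qquad\sum_{k\in I_n}Q_k^*Q_k\le C.$$
For the first term take $P_k=\diag(B_{ik}1_{i\ne k})$ and $Q_k=B^\sharp\diag(B_{kj}1_{j\neq k})$, and similarly for the second. For the others take the $k$-th column and row of $Y$, $T$ or $\Pi$, without the diagonal entry. It follows that $\|\Xi\|\le C\Lambda^2$ and $\|\E_n\Xi\Xi^*\|+\|\E_n\Xi^*\Xi\|\le C\Lambda^2/n$. Moreover $\|\sum_ka_kP_kQ_k\|\le C\max|a_k|$ by the Cauchy--Schwarz inequality. With \eqref{tau} this gives, in operator norm,
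$$n\E_n\Xi=w^2Y^2-T^2-\iota\Pi+O(\Lambda)=\iota(T\Pi+\Pi T)+O(\Lambda)=O(\Lambda),$$
because the row and column sums of $T_1$ are $O(\Lambda)$ by \eqref{rows}.

Let $\cR=(1-T)^{-1}$. By the Schur complement formula, $1-T'+\Xi$ has inverse $\cR|_{I_{n-1}}$. So $\cR'$ exists, is bounded, and
$$\cR'=(\cR+\Delta_n)|_{I_{n-1}},\qquad\Delta_n=\cR\Xi\cR+\cR\Xi\cR'\Xi\cR.$$
Since $\|\E_n\Xi\cR'\Xi\|\le C\|\E_n\Xi\Xi^*\|^{1/2}\|\E_n\Xi^*\Xi\|^{1/2}$, these increments have size $\Lambda_n$. Hence
$$\|\cR^{(n)}-1\|\le\|(\cR^{(N)}-1)|_{I_n}\|+C\bar n^{-1/3}.$$
Let $r_k$ be the rows of $\cR^{(N)}-1=T^{(N)}\cR^{(N)}$. They satisfy $|r_k|^2\le CN^{-\alpha}$ and $\sum_kr_k^*r_k\le C$, with constants independent of $C_0$. If each site were kept independently with probability $n/N$, inequality \eqref{freedman} would give
$$\|(\cR^{(N)}-1)|_{I_n}\|^2\le\Big\|\sum_{k\in I_n}r_k^*r_k\Big\|\le\frac{Cn}N+N^{-9\alpha/20}$$
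outside an event of probability $2N\exp(-cN^{\alpha/10})$. Conditioning on the cardinality $n$ multiplies this probability by at most $N+1$. We add these events, for all $n$, to the exceptional event, and obtain \eqref{G1} for $C_0$ large.

\medskip\noindent{\it Step 2: fourth powers.} Let $u=\sum_j|B_{ij}|^4$, $f_j=|B_{ij}|^2\bar B_{ij}$ and $t_j=|B_{ij}|^2$. From $|a+h|^4\le|a|^4+4|a|^2\Re(\bar ah)+8|a|^2|h|^2+3|h|^4$ we get
$$u'-u\le4\Re\big(\tau B_{ik}(Bf)_k\big)+Ct_k\big((T_1+\Pi)t\big)_k+C\Lambda^4t_k.$$
We have $|Bf|\le C\Lambda^2$, $|t|_1\le C$, $|t|_\infty\le\Lambda^2$ and $|(T_1+\Pi)t|_\infty\le C\Lambda^2$. So the first and last terms have size $\Lambda^3$, and so has the middle term once its conditional mean is subtracted. This mean is $\frac Cnt^*(T_1+\Pi)t\le\frac Cn(\theta_nu+\frac1n)$. Therefore
$$u^{(n)}\le CN^{-\alpha}+C\Lambda_n^3\bar n^\epsilon+\frac Cn+C\sum_{m>n}\frac{\theta_m}mu^{(m)},$$
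and $u^{(n)}\le C/\bar n$. Columns are treated in the same way, which proves \eqref{G2}.

\medskip\noindent{\it Step 3: the diagonal.} Let $v=(B_{ii})_{i\in I_n}$. The increments
$$\tau B_{ik}B_{ki}1_{k\ne i}-\frac1n(T_3v)_i$$
are $O(\Lambda^2+\Lambda/n)$. Their conditional mean is $O(\Lambda^2/n)$ by \eqref{tau}, and their second moment is $O(\bar n^{-1+\delta/2}/n)$ by \eqref{G2}. So they have size $\bar n^{-1/2+\delta/4}$. Choose $p\geq2$ with $n^{1/p}\le\bar n^\epsilon$ for all $n\le N$. The matrix $T_3$ is bounded on $\ell^\infty$, so by the Riesz--Thorin theorem its norm on $\ell^p$ is at most $C\theta_n^{2/p}$. Thus
$$|v^{(n)}|_p\le C\bar n^{-1/2+\delta/4+2\epsilon}+C\sum_{m>n}\frac{\theta_m^{2/p}}m|v^{(m)}|_p,$$
and \eqref{G3} follows.

\medskip\noindent{\it Step 4: the other entries.} By \eqref{rows}, \eqref{tau}, \eqref{G2} and \eqref{G3}, the increments $\tau B_{ik}B_{kj}1_{k\ne i,j}$ have size $\bar n^{-1/2+\delta/2}$. This gives \eqref{G4}. $\Box$

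\section{Estimation of the resolvent}\label{resolv}

We first bound the resolvent in a given direction while some sites are still open.

\begin{lemma}\label{iso}
Let $\epsilon>0$ and $N^\epsilon\le m\le N$, and let $u$ be an $\F_m$-measurable unit vector supported on $I_m$. With overwhelming probability, uniformly in $u$, one has $|u^*R^{I_n}u|\le C$ for all $N^\epsilon\le n\le m$.
\end{lemma}

\pf{Lemma \ref{iso}} Put $\varphi=u^*R^{I_n}u$ and, for $j\in I_n$, $p_j=u^*R^{I_n}e_j$ and $q_j=e_j^*UR^{I_n}u$. By Lemma \ref{alg}, $|p|^2=|q|^2=2\Re\varphi-1$ and
$$\varphi'=\varphi+\frac\tau\kappa p_kq_k,\qquad p_j'=p_j+\tau p_kB_{kj},\qquad q_j'=q_j+\tau B_{jk}q_k.$$
At stage $m$ we have $\varphi=1$, so the initial vectors $p^0,q^0$ have norm one. Take $\delta=1/10$, and let $C_1$ bound $|\tau|/\kappa$ at good stages. Stop when a stage is not good or $|\varphi|>C_1+2$.

Until then the increments of $p_j$ and $q_j$ have size $\Lambda_n=\bar n^{-2/5}$. So with overwhelming probability $|p_j-p_j^0|+|q_j-q_j^0|\le\bar n^{-1/3}$ for $j\in I_n$, and we also stop if this fails. The increments $\tau(p_kq_k-p_k^0q_k^0)$ are then bounded by $C\bar n^{-1/3}(|q_k|+|p_k^0|)$ and have conditional mean $O(\Lambda_n/n)$. They have size $\bar n^{-1/3}$, and their sum is $o(1)$ with overwhelming probability. Each site is closed only once, so the terms $\tau p_k^0q_k^0/\kappa$ contribute at most $C_1$ in total. Hence $|\varphi|\le1+C_1+o(1)$ up to and including the stopping time. With overwhelming probability we therefore never stop. $\Box$

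\medskip
To close the last sites we need a substitute for the Wegner estimate. Since the $\zeta_j$ may have atoms, we shift the energy by a bounded number of level spacings.

\begin{lemma}\label{wegner}
Let $U(z)$ be an admissible family, and let $F$ be an independent uniform pair of sites. There are deterministic $x_N\in[0,1]$ such that $1-DU(x_N)$ is almost surely invertible and
\begin{equation}\label{tail}
\PP\big(\|(1-DU(x_N))^{-1}|_F\|>t\big)\le Ct^{-1/24},\qquad1\le t\le N^{\alpha/2}.
\end{equation}
\end{lemma}

\pf{Lemma \ref{wegner}} The real zeros of $\det(1-DU(z))$ are isolated, so almost sure invertibility holds for almost every real $x$. Write $R^I(z)$ for the resolvents of $U(z)$. Let $n\le N^{\alpha/10}$ and $y=n^2$, and let $I$ be a uniform set of $n$ sites outside $F$. The function $\Sigma(z)=(U(z)R^{I\cup F}(z))|_F$ is holomorphic on $\C^+$. It is a contraction there: if $v$ is supported on $I\cup F$ and $\psi=R^{I\cup F}v$, then $|\psi|^2=|v|^2+|U\psi|^2-|1_{I\cup F}U\psi|^2$.

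Proposition \ref{apriori} gives $\E\|\Sigma(x)-s\|\le Cn^{-1/3}$ for almost all $|x|\le N^{1/4}$. By Poisson's formula,
$$\E\|\Sigma(iy)-s\|\le Cn^{-1/3}+CyN^{-1/4}\le Cn^{-1/3}.$$
By Lemma \ref{alg} (iii), $\|R^I(iy)|_F\|\le C$ outside an event of probability $Cn^{-1/3}$. The matrix $Y=R^\emptyset(iy)-R^I(iy)$ has rank at most $n$, and norm at most $CN/y$ by \eqref{family}. Averaging over $F$ given $I$, we get $\E\|Y|_F\|\le CN^{-1}\E\|Y\|_1\le C/n$. So $\|R^\emptyset(iy)|_F\|\le C$ outside an event of probability $Cn^{-1/3}$.

For $v\in\C^F\setminus\{0\}$, the function $h(z)=v^*R^\emptyset(z)v$ has positive real part on $\C^+$. The positive harmonic function $\Re\sqrt h\geq\sqrt{|h|/2}$ dominates the Poisson integral of its boundary values, so $\int_0^1|h(x)|^{1/2}dx\le Cy|h(iy)|^{1/2}$. By polarization and Markov's inequality,
$$\int_0^1\PP\big(\|R^\emptyset(x)|_F\|>n^6\big)\,dx\le Cn^{-1/3}+Cyn^{-3}\le Cn^{-1/3}.$$
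Multiply by $n^{1/4}$, sum over dyadic $n$, and choose $x_N$ at which the integrand is bounded and invertibility holds. $\Box$

\medskip
From now until the end of Section \ref{ident}, $U$ stands for $U(x_N)$, and $K$ is defined by \eqref{defK}.

\begin{proposition}\label{replica}
Let $\epsilon>0$.
\begin{itemize}
\item[(i)] With high probability, $\max_{i,j}|K_{ij}|\le N^\epsilon$.
\item[(ii)] Let $L=\lfloor N^a\rfloor$ with $0<a<1$, $J=I_L$ and $Z=(2R^\emptyset-1)|_J$. There is an event $\cA$ of high probability with the following property. If $(\tilde Z,\tilde\cA)$ is a conditionally independent copy of $(Z,\cA)$ given $\F_L$, then for each $p$
$$\E\big[1_{\cA\cap\tilde\cA}|\Tr Z\tilde Z^*|^{2p}\big]\le C_p(LN^\epsilon)^{2p}.$$
\end{itemize}
\end{proposition}

\pf{Proposition \ref{replica}} Let $n_0=\lceil N^{\epsilon'}\rceil$ with $\epsilon'$ small, $I=I_{n_0}$ and $Z_0=(R^\emptyset-1)|_I$. By \eqref{tail} and a union bound, $\|Z_0\|\le n_0^{100}$ with high probability. Lemma \ref{alg} gives $R^\emptyset=R^I+R^IZ_0R^{I*}$ and, for unit vectors $u$,
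\begin{equation}\label{close}
|u^*R^\emptyset u|\le(1+2\|Z_0\|)\,|u^*R^Iu|.
\end{equation}
Lemma \ref{iso} with $m=N$ and polarization now give (i).

With overwhelming probability, all stages $n\geq n_0$ are good and satisfy $\max_j|R^{I_n}_{jj}|\le C$. At such a stage $n\le L$, Lemma \ref{alg} (i), (ii) give
\begin{align*}
\E_n\|(R^{I_{n-1}}-R^{I_n})|_J\|_1&\le\frac Cn\sum_{k\in I_n}|1_JR^{I_n}e_k|\,|e_k^*UR^{I_n}1_J|\\
&\le\frac Cn\Tr(2\Re R^{I_n}-1)|_J\le\frac{CL}n.
\end{align*}
Similarly $\|(R^IZ_0R^{I*})|_J\|_1\le CL\|Z_0\|$. Summing over $n$ and using Markov's inequality, we see that
$$\cA=\{\|Z_0\|\le n_0^{100},\ \|Z\|_1\le Ln_0^{101}\}$$
has high probability. Construct the copy from $\F_L$ and auxiliary variables, and apply Lemma \ref{iso} with $m=L$ to an orthonormal basis of eigenvectors $u$ of $\tilde Z$. By \eqref{close}, with overwhelming probability,
$$1_{\cA\cap\tilde\cA}|\Tr Z\tilde Z^*|\le1_{\cA\cap\tilde\cA}\|\tilde Z\|_1\max_u|u^*Zu|\le CLn_0^{201}.$$
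The left side is always at most $L^2n_0^{202}$, and (ii) follows. $\Box$

\section{Gaussian approximation of the scattering matrices}\label{gauss}

Fix $r$, and consider the last $r$ sites $k_1,\ldots,k_r$. Put $x^{(n)}_{ab}=\sqrt nB^{(n)}_{k_ak_b}$, where $a,b\le r$ range over the pairs $a<b$ if $\beta=1$, and over the pairs $a\ne b$ if $\beta=2$. Let $\mathsf g=(\mathsf g_{ab})$ be independent standard complex Gaussian variables with the same indices.

\begin{proposition}\label{clt}
Let $P$ be a polynomial in these variables and their conjugates, and let $\epsilon>0$. For $N^\epsilon\le L\le N^{\alpha/2}$,
$$\E P(x^{(L)})=\E P(\mathsf g)+O(N^\epsilon L^{-1/5}).$$
\end{proposition}

\pf{Proposition \ref{clt}} For $L\le n\le L^2$, Proposition \ref{apriori} gives $B_{ij}\prec n^{-1/2}$ and $\|T\|\prec n^{-1/5}$. Since $\|B\|\le C$ always holds, exceptional events are negligible in the expectations below. We abbreviate $k_a$ to $a$ in indices. Given $\F_n$, the tuple $(k_1,\ldots,k_r)$ is uniform among distinct tuples in $I_n$. Let $\E_n^+$ be the expectation given $\F_n$ and this tuple; under it, $k$ is uniform among the other $n-r$ sites. By \eqref{step},
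$$x'_{ab}=\sqrt{1-1/n}\,(x_{ab}+h_{ab}),\qquad h_{ab}=\sqrt n\,\tau B_{ak}B_{kb}\prec n^{-1/2}.$$
By \eqref{tau}, up to errors $\prec n^{-1/2}$,
\begin{align}
n\E^+_nh_{ab}&=\gamma\sqrt n\sum_kB_{ak}B_{kk}B_{kb},\label{m1}\\
n\E^+_nh_{ab}\bar h_{a'b'}&=n\sum_kB_{ak}B_{kb}\bar B_{a'k}\bar B_{kb'},\label{m2}\\
n\E^+_nh_{ab}h_{a'b'}&=\gamma n\sum_kB_{ak}B_{kb}B_{a'k}B_{kb'}.\label{m3}
\end{align}
We estimate these sums in quadratic mean over the tuple. In this sense an entry of an $n\times n$ matrix $Y$ is at most $C\|Y\|_2/n$. As $\|B\,\diag(B_{kk})B\|_2\prec1$, the sum \eqref{m1} is $\prec n^{-1/2}$.

If $\{a,b\}\ne\{a',b'\}$, some index occurs only once in \eqref{m2} and \eqref{m3}. As a function of this index, each sum is $B$, $\bar B$, $B^T$ or $B^*$ applied to a vector of norm $\prec1$. It is therefore $\prec n^{-1/2}$ in quadratic mean.

If $(a',b')=(a,b)$, the two sums are the $(a,b)$ entries of $n(T_1+\Pi)^2$ and $nT_2(B\circ B)$. If $(a',b')=(b,a)$, which only occurs for $\beta=2$, they are those of $nT_4^2$ and $nT_3(B\circ B^T)$. All the factors here have Hilbert--Schmidt norm $\prec1$. So all these sums are $\prec n^{-1/5}$ in quadratic mean, apart from the term $n\Pi_{ab}=1$.

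Taylor's formula now gives, for any $\epsilon>0$,
$$\E P(x^{(n-1)})=\E P(x^{(n)})+\frac1n\E\,\mathcal LP(x^{(n)})+O(N^\epsilon n^{-6/5}),$$
where $\mathcal L=\sum(\partial_{ab}\bar\partial_{ab}-\frac12x_{ab}\partial_{ab}-\frac12\bar x_{ab}\bar\partial_{ab})$. By linearity we may assume that $P$ is a complex Hermite polynomial of degree $q\geq1$, so that $\mathcal LP=-\frac q2P$ and $\E P(\mathsf g)=0$. Iterating from $L^2$ down to $L$ gives $|\E P(x^{(L)})|\le CN^\epsilon(L^{-1/2}+L^{-1/5})$. $\Box$

\section{Rotational invariance of random submatrices}\label{invar}

Let $j_1,j_2,\ldots$ be i.i.d.\ uniform sites, independent of everything else. We denote by $\langle\cdot\rangle$ the average over these sites alone, and we put $K_\ell=(K_{j_aj_b})_{a,b\le\ell}$. The following statement is the key step of the paper.

\begin{theorem}\label{inv}
Let $\Phi$ be a polynomial in the entries of an $\ell\times\ell$ matrix, $O\in\mathbb O_\ell$, and $f$ a bounded measurable real function of $\ell$ phases. Put $\mathsf f=f(\zeta_{j_1},\ldots,\zeta_{j_\ell})$ and $f_0=\E f(\zeta_1,\ldots,\zeta_\ell)$. Then
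$$\langle\mathsf f\,\Phi(OK_\ell O^*)\rangle-f_0\langle\Phi(K_\ell)\rangle\longrightarrow0\quad\text{in probability.}$$
\end{theorem}

\pf{Theorem \ref{inv}} We may assume that $\Phi(X)=\prod_{t=1}^pX_{a_tb_t}$. Let $L=\lfloor N^{\alpha/(p+3)}\rfloor$ and $J=I_L$, and use the notations of Lemma \ref{norm}.

\medskip\noindent{\it Step 1: decoupling.} Let $F$ be a uniform tuple of $2\ell$ distinct sites outside $J$. Then $(J\cup F,F)$ has the law of $(I_{L+2\ell},(k_1,\ldots,k_{2\ell}))$. The matrix $B$ attached to $S^{J\cup F}$ is independent of the phases on $F$. By Lemma \ref{norm} (i) and Proposition \ref{apriori},
\begin{equation}\label{expand}
B_{ij}\prec L^{-1/2},\qquad\cN^J_{ij}-\delta_{ij}-\frac2\kappa\dd_iB_{ij}\dd_j\prec L^{-1}\qquad(i,j\in F).
\end{equation}
Fix a small $\epsilon>0$. By a union bound these estimates hold, with a factor $N^\epsilon$, for all $F$ at once, on an event $\Omega\in\F_L$ of overwhelming probability.

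By Proposition \ref{replica} (i) we may restrict the average $\langle\cdot\rangle$ to sites outside $J$, and we do so. Let $Y$ be the $\ell\times L$ matrix with rows $j_1,\ldots,j_\ell$ of $\mathcal Y$. By Lemma \ref{norm} (ii) and \eqref{expand}, $\|K_\ell+iYZY^*\|\prec L^{-1/2}$. Using Proposition \ref{replica} (i) again, it is enough to prove the statement with $YZY^*$ in place of $K_\ell$. If $y_1,\ldots,y_\ell$ are the rows of $Y$, then
$$\Phi(YZY^*)=\Theta(Y)\cdot Z^{\otimes p},\qquad\Theta(Y)=\bigotimes_{t=1}^p(y_{a_t}\otimes\bar y_{b_t}),$$
where the dot is the bilinear pairing of coordinates. We must therefore show that $H\cdot Z^{\otimes p}\to0$ in probability, where
$$H=\langle\mathsf f\,\Theta(OY)-f_0\Theta(Y)\rangle.$$
The tensor $H$ is $\F_L$-measurable.

\medskip\noindent{\it Step 2: the norm of $H$.} Let $(\tilde Y,\tilde{\mathsf f})$ come from a second independent tuple of sites, and let $\Gamma=\sqrt L\,Y\tilde Y^*$. The scalar product of $\Theta(Y)$ and $\Theta(\tilde Y)$ equals $L^{-p}P(\Gamma)$, with $P(\Gamma)=\prod_t\Gamma_{a_ta_t}\bar\Gamma_{b_tb_t}$. Hence
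\begin{equation}\label{normH}
L^p|H|^2=\big\langle\mathsf f\tilde{\mathsf f}P(O\Gamma O^*)-\mathsf ff_0P(O\Gamma)-f_0\tilde{\mathsf f}P(\Gamma O^*)+f_0^2P(\Gamma)\big\rangle.
\end{equation}
On $\Omega$ the rows of $Y$ and $\tilde Y$ are bounded, so tuples with a repeated site contribute $O(L^p/N)=O(1/L)$. For distinct sites, $\mathcal Y\mathcal Y^*=\Re\cN^J$ and \eqref{expand} show that the entries of $\Gamma$ are
$$\frac{\sqrt L}\kappa\big(\dd_iB_{ij}\dd_j+\overline{\dd_jB_{ji}\dd_i}\big)+O(N^\epsilon L^{-1/2}),$$
with $i$ in the first tuple and $j$ in the second. Take expectations in \eqref{normH} and apply Proposition \ref{clt}, conditionally on the $2\ell$ phases. Up to an error $O(N^{C\epsilon}L^{-1/5})$, we may replace $\Gamma$ by a matrix with i.i.d.\ centered Gaussian entries, real if $\beta=1$ and circular if $\beta=2$, independent of these phases. Its law is invariant under left and right multiplication by $\mathbb O_\ell$, so the four terms cancel. Thus
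\begin{equation}\label{smallH}
\E\big[1_\Omega|H|^2\big]\le CN^{C\epsilon}L^{-p-1/5}.
\end{equation}

\medskip\noindent{\it Step 3: two replicas.} With $\cA$ and $\tilde Z$ as in Proposition \ref{replica}, the Cauchy--Schwarz inequality gives
\begin{align*}
\E_L\big[1_\cA|H\cdot Z^{\otimes p}|^2\big]&=(H\otimes\bar H)\cdot\E_L\big[1_\cA Z^{\otimes p}\otimes\bar Z^{\otimes p}\big]\\
&\le|H|^2\,\Big(\E_L\big[1_{\cA\cap\tilde\cA}|\Tr Z\tilde Z^*|^{2p}\big]\Big)^{1/2}.
\end{align*}
By \eqref{smallH}, Proposition \ref{replica} (ii) and Markov's inequality, the right side is at most $N^{C\epsilon}L^{-1/5}$ with high probability. Here $C$ depends only on $p$, so this tends to zero if $\epsilon$ is small enough. $\Box$

\section{Identification of the limit}\label{ident}

Let
$$t_k=\Tr(K/N)^k=\langle K_{j_1j_2}K_{j_2j_3}\cdots K_{j_kj_1}\rangle,\qquad\sigma=1+|t_1|+\sqrt{t_2},$$
so that $|t_k|\le\sigma^k$. Let also $m_p=\max(\langle|K_{j_1j_1}|^p\rangle,\langle|K_{j_1j_2}|^p\rangle)$.

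\begin{lemma}\label{moments}
There is an absolute constant $C$ such that, for each even $p$, $m_p\le(Cp\sigma)^p$ with high probability. Moreover the variables $\sigma=\sigma_N$ are tight.
\end{lemma}

\pf{Lemma \ref{moments}} Below, $o(1)$ is meant in probability. By Theorem \ref{inv}, $\langle(v^*K_\ell v)^p\rangle=\langle K_{j_1j_1}^p\rangle+o(1)$ for unit vectors $v$, real if $\beta=1$. This is uniform in $v$, since the polynomials involved span a finite-dimensional space. Polarization gives $m_p\le2^p\langle K_{j_1j_1}^p\rangle+o(1)$. Next, average over the direction $v$ of a standard Gaussian vector $w$. Since $\E|w|^{2p}\geq\ell^p$,
$$\langle K_{j_1j_1}^p\rangle\le\ell^{-p}\langle\E_w(w^*K_\ell w)^p\rangle+o(1).$$
By Wick's formula the right side is a sum of at most $(2p-1)!!$ terms $\langle\ell^{-p}\prod_i\Tr K_\ell^{p_i}\rangle$, with $\sum p_i=p$. Expand the traces. A choice of $p$ distinct indices gives $\prod t_{p_i}$. The other choices form a fraction at most $p^2/\ell$, and each gives at most $m_p$ by H\"older's inequality. Thus
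$$m_p\le2^p(2p-1)!!\,(\sigma^p+p^2m_p/\ell)+o(1),$$
and the first claim follows by taking $\ell$ large.

Let $Q=|K_{j_1j_1}|+|K_{j_1j_2}|$. If $\sigma\geq2$, then $\langle Q^2\rangle\geq t_1^2+t_2\geq\sigma^2/8$, while $\langle Q^4\rangle\le C\sigma^4$ with high probability. The Paley--Zygmund inequality gives $\PP(\sigma>4t)\le C\,\PP(Q>t)+o(1)$ for $t\geq1$, and we conclude by \eqref{tail}. $\Box$

\begin{proposition}\label{circular}
For each $\ell$, the unitary matrix $W_\ell$ defined by $iK_\ell=(1+W_\ell)(1-W_\ell)^{-1}$ converges in distribution to the circular ensemble.
\end{proposition}

\pf{Proposition \ref{circular}} {\it Step 1: invariance of the limit.} Theorem \ref{inv} extends to bounded continuous $\Phi$. Indeed, take $0\le f\le1$ and work on $\{\sigma\le M\}$. With high probability, the moments up to any fixed order of the measures $\langle\mathsf f\,\delta_{OK_\ell O^*}\rangle$ and $f_0\langle\delta_{K_\ell}\rangle$ differ by $o(1)$ and obey the bounds of Lemma \ref{moments}. A measure obeying all these bounds is determined by its moments. So the claim follows by compactness, and then by the tightness of $\sigma$.

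By Lemma \ref{norm} (i) with $J=\emptyset$, when the sites are distinct, $W_\ell=\dd\hat S\dd$, where $\dd=\diag(\dd_{j_1},\ldots,\dd_{j_\ell})$ and $\hat S$ is a unitary matrix independent of $\dd$. Pass to a subsequence along which $(K_\ell,\hat S,\dd)$ converge jointly in law for all $\ell$, and keep the same letters for the limits. Taking expectations in the extended Theorem \ref{inv}, we find that $W_\ell$ is invariant under conjugation by $\mathbb O_\ell$, and that it is also independent of $\dd$. Therefore the law of $d\hat Sd$ is the same for all $d$ in the support of $\dd$. As $\dd_j^2$ is not constant, the law of $W_\ell$ is invariant under $W\mapsto\Delta W\Delta$ for some $\Delta=\diag(e^{i\phi},1,\ldots,1)$ with $\sin\phi\ne0$.

\medskip\noindent{\it Step 2: the symmetry group.} Let $\ell\geq2$. If $\beta=2$, the unitary matrices $Q$ such that $W\mapsto QW$ preserves the law form a closed normal subgroup. It contains the non-scalar matrix $\Delta^2$, hence all of $SU(\ell)$.

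If $\beta=1$, the unitary matrices $Q$ such that $W\mapsto QWQ^T$ preserves the law form a closed group containing $\mathbb O_\ell$ and $\Delta$. Its Lie algebra contains the real antisymmetric matrices and
$$\Delta(E_{12}-E_{21})\Delta^{-1}=\cos\phi\,(E_{12}-E_{21})+i\sin\phi\,(E_{12}+E_{21}).$$
The orthogonal conjugates of $E_{12}+E_{21}$ span the real symmetric traceless matrices, so this group also contains $SU(\ell)$.

In both cases $SU(\ell)$ acts transitively on the unitary (respectively symmetric unitary) matrices of given determinant. So, conditionally on its determinant, $W_\ell$ is distributed as in the circular ensemble.

\medskip\noindent{\it Step 3: the determinant.} It remains to show that $\det W_\ell$ is uniform. Let $w=(W_\ell)_{\ell\ell}$. The action of $Q=\diag(e^{it},1,\ldots,1)$ permutes the conditional laws above transitively and does not change $w$. Hence $w$ is independent of $\det W_\ell$ and has the same law as in the circular ensemble. In particular this law is rotationally invariant, and $\sqrt\ell\,w$ tends to a nondegenerate complex Gaussian as $\ell\to\infty$.

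Since $K_{\ell-1}$ is a corner of $K_\ell$, the matrix $W_{\ell-1}$ is the Schur complement of the last entry in $W_\ell-E_{\ell\ell}$. Also $\det(W_\ell-E_{\ell\ell})=(1-\bar w)\det W_\ell$. Thus
$$\det W_{\ell-1}=-\frac{1-\bar w}{1-w}\det W_\ell.$$
For each integer $q\ne0$ we deduce
$$|\E(\det W_{\ell-1})^q|=|\E\cos(2q\arg(1-w))|\;|\E(\det W_\ell)^q|.$$
By Fatou's lemma, the first factor is at most $1-c_q/\ell$ for large $\ell$. The infinite product of these factors vanishes, so $\E(\det W_\ell)^q=0$ for all $\ell\geq1$. This identifies every subsequential limit. $\Box$

\medskip
We can now read off the large eigenvalues of the full matrix.

\begin{theorem}\label{core}
Let $G=h^*Kh+\Delta$, where $\Delta$ is a real diagonal matrix with $\|\Delta\|\le C$, and $h=\diag(h(\zeta_j))$ for a bounded measurable function with $\varrho=\E|h(\zeta_1)|^2>0$. Then the points $N\varrho/(\pi\lambda)$, where $\lambda$ runs over the nonzero eigenvalues of $G$, converge in distribution to $\Sine_\beta$.
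\end{theorem}

\pf{Theorem \ref{core}} Let $k\geq2$. We have $\|\Delta/N\|_2\to0$ and $\|K/N\|_2\le\sigma$. So Theorem \ref{inv}, with $f=\prod_a|h(\zeta_a)|^2$, gives $\Tr(G/N\varrho)^k-t_k\to0$ in probability. On the other hand, separating the terms with distinct indices as in Lemma \ref{moments},
$$\big\langle(\Tr(K_\ell/\ell)^k-t_k)^2\big\rangle\le C_km_{2k}/\ell.$$
So $\Tr(G/N\varrho)^k-\Tr(K_\ell/\ell)^k\to0$ in probability as $N\to\infty$ and then $\ell\to\infty$, and the Hilbert--Schmidt norms of both matrices are tight.

Let $\varphi$ be continuous with compact support, and put $\psi(x)=\varphi(1/\pi x)$, $\psi(0)=0$. The function $\psi(x)/x^2$ is continuous. Approximating it by polynomials on compact sets, we obtain $\Tr\,\psi(G/N\varrho)-\Tr\,\psi(K_\ell/\ell)\to0$ in the same sense. If $\phi_a\in(-\pi,\pi]$ are the eigenangles of $W_\ell$, the eigenvalues of $K_\ell$ are $\cot(\phi_a/2)$, and so
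$$\Tr\,\psi(K_\ell/\ell)=\sum_a\varphi\Big(\frac\ell\pi\tan\frac{\phi_a}2\Big).$$
By Proposition \ref{circular} and the definition of $\Sine_\beta$, this converges in distribution to the sum of $\varphi$ over $\Sine_\beta$, as $N\to\infty$ and then $\ell\to\infty$. Hence $\Tr\,\psi(G/N\varrho)$ has this limit too. Since $\varphi$ is arbitrary, the theorem follows. $\Box$

\section{Convergence of eigenvalues}

Here is the precise formulation of our main result.

\begin{theorem}\label{main}
Let $A_N$ be deterministic Hermitian matrices of bounded norm satisfying (A1), (A2) and (A3). Let $V_N$ be diagonal with i.i.d.\ entries, whose law $\mu$ has at least three points in its support, and let $M_N=A_N+V_N$. Let $E$ be any point in the bulk of $\mu\boxplus\nu$.
\begin{itemize}
\item[1)] The point process $\sum_i\delta_{N\rho(E)(\lambda_i(M_N)-E)}$ converges in distribution to $\Sine_\beta$.
\item[2)] For each $\epsilon>0$, with high probability, every unit eigenvector $\psi$ of $M_N$ whose eigenvalue is within $N^{-1+\epsilon}$ of $E$ satisfies $|\psi|_\infty\le N^{-1/2+3\epsilon}$.
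\end{itemize}
\end{theorem}

\pf{Theorem \ref{main}} Take the family of Proposition \ref{reduce} and the shifts $x_N$ of Lemma \ref{wegner}, and let $E_N=E+x_N/N$ and $G=(E_N-M_N)^{-1}$. By \eqref{cayleyG} and \eqref{defK}, $G=h^*Kh+\Delta$ with $h_j=\sqrt\eta/(\cc_j\bar\xi_j)$ and $\Delta$ diagonal. Both are bounded, since $|\xi_j|\geq\eta$. The matrix $\Delta$ is real because $G$ and $K$ are Hermitian, and $h_j$ is a function of $\zeta_j$ because $v_j\mapsto\zeta_j$ is injective. By \eqref{comp} and \eqref{sub},
$$\E|h_j|^2=\E\frac{\Im\omega_2}{|\omega_2-v_j|^2}=-\Im g=\pi\rho(E).$$
Theorem \ref{core} thus says that the points $N\rho(E)(E-\lambda_i)+\rho(E)x_N$ converge to $\Sine_\beta$. The sequence $x_N$ is deterministic and bounded, and $\Sine_\beta$ is invariant under translations and reflection. This proves 1). For 2), write $\psi=(E_N-\lambda)G\psi$ and use Proposition \ref{replica} (i). $\Box$

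\medskip
We turn to the multiplicative model.

\begin{theorem}\label{unitary}
Let $U_N$ be deterministic unitary matrices such that $\max_{i,j}|(U_N)_{ij}|=O(N^{-c})$ for some $c>0$ and $\|(1-U_N\circ\bar U_N+\Pi)^{-1}\|\le C$. Assume either that $U_N$ is symmetric ($\beta=1$), or that $\|(1-U_N\circ U_N^*)^{-1}\|\le C$ ($\beta=2$). Let $D$ be diagonal with independent uniform phases, and let $\phi_i\in(-\pi,\pi]$ be the eigenangles of $DU_N$. Then $\sum_i\delta_{N\phi_i/2\pi}$ converges in distribution to $\Sine_\beta$.
\end{theorem}

\pf{Theorem \ref{unitary}} Here $s=\gamma=0$, and $e^{iz/N}U_N$ is an admissible family. The shift $x_N$ does not change the law of $DU_N$. The eigenvalues of $K$ are $\cot(\phi_i/2)$, and Theorem \ref{core} applies with $G=K$. $\Box$

\medskip
For example, the discrete Fourier transform multiplied by random phases has the local statistics of the COE.

Finally, as observed in \cite{BG}, independent phases arise without any disorder in quantum graphs. Consider the star graph made of $N$ intervals $[0,L_j]$ joined at $0$, and a Hermitian unitary matrix $U_N$. Let $\mathcal H_N$ be the operator $-d^2/dx^2$ on functions $f=(f_j)_{j\le N}$, with the self-adjoint boundary conditions
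$$f_j'(L_j)=0,\qquad U_Nf(0)=f(0),\qquad U_Nf'(0)=-f'(0).$$
Vertex matrices which scatter equally into the other edges were introduced in \cite{HSW}. Denote the positive eigenvalues of $\mathcal H_N$, with multiplicity, by $\mathsf k_m^2$, $\mathsf k_m>0$.

\begin{corollary}\label{graph}
Assume that $U_N$ satisfies the hypotheses of Theorem \ref{unitary}, that the $L_j$ are rationally independent, and that $\max_j|L_j-1|\to0$. Let $\mathsf k$ be uniform in $[0,T]$. Then $\sum_m\delta_{N(\mathsf k_m-\mathsf k)/\pi}$ converges in distribution to $\Sine_\beta$ as $T\to\infty$ and then $N\to\infty$.

In particular, the limit is $\Sine_1$ if $N$ runs over the powers of two, $U_N$ is the normalized Sylvester--Hadamard matrix and $L_j=2^{j/N^2}$.
\end{corollary}

\pf{Corollary \ref{graph}} Let $\mathsf L=\diag(L_j)$. For $f=ae^{-i\mathsf kx}+a'e^{i\mathsf kx}$ with $a,a'\in\C^N$, the boundary conditions read $a'=U_Na$ and $a=e^{2i\mathsf k\mathsf L}a'$. So the numbers $\mathsf k_m-\mathsf k$ are the $x>-\mathsf k$ at which $e^{2ix\mathsf L}DU_N$ has eigenvalue $1$, where $D=e^{2i\mathsf k\mathsf L}$. The eigenangles of this matrix, extended $2\pi$-periodically, can be labelled as analytic functions $\phi_a(x)$. First order perturbation theory gives $2\min L_j\le\phi_a'\le2\max L_j$. Each of them therefore vanishes exactly once, at $-(1+o(1))\phi_a(0)/2$, and the configuration of zeros depends continuously on $D$. By Weyl's equidistribution theorem, $D$ tends in law to independent uniform phases as $T\to\infty$. We conclude by Theorem \ref{unitary}. In the example, $U_N\circ\bar U_N=\Pi$, and the lengths are rationally independent because $x^{N^2}-2$ is irreducible. $\Box$

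\section{Appendix}

We use the matrix Freedman inequality \cite[Corollary 1.3]{Tropp}. Let $X_m$ be $d\times d$ martingale differences with $\|X_m\|\le r$. Assume that the sums of the conditional expectations of $X_mX_m^*$, and of $X_m^*X_m$, both have norm at most $v$. Then
\begin{equation}\label{freedman}
\PP\Big(\max_l\Big\|\sum_{m\le l}X_m\Big\|\geq t\Big)\le2d\exp\Big(-\frac{t^2/2}{v+rt/3}\Big).
\end{equation}

\pf{Lemma \ref{mart}} Split the stages into blocks $b/2<m\le\min(b,N)$, where $b$ is a power of two, and put $\bar b=\min(b,N^\alpha)$. Condition on the past at the beginning of a block. At most $b^2$ indices then have nonzero increments in the block, and all matrices act on a known space of dimension at most $b$. The conditional means add up to at most $C\bar b^{-\vartheta}$ in norm. The centered increments satisfy the hypotheses of \eqref{freedman} with $r=C\bar b^{-\vartheta}$ and $v=C\bar b^{-2\vartheta}$. So all partial sums within the block are at most $C\bar b^{-\vartheta+\epsilon/2}$, outside an event of probability $2b^3\exp(-c\bar b^{\epsilon/2})$.

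Now sum over the blocks with $b\geq n_0$. We have $b\le2\bar b^{1/\alpha}$, so the total exceptional probability is at most $C\exp(-\bar n_0^{\epsilon/3})$. The bounds $\bar b^{-\vartheta+\epsilon/2}$ decrease geometrically until $b$ reaches $N^\alpha$, and $O(\log N)$ blocks remain after that. Their sum over $b\geq n$ is therefore at most $C\bar n^{-\vartheta+\epsilon}$. $\Box$

\end{document}
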